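\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\STOP}{\mathrm{STOP}}
\newcommand{\SOr}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\sL}{\mathcal L}
\newcommand{\coef}{\operatorname{coef}}
\newcommand{\sign}{\operatorname{sign}}

\title[Pontryagin classes and Milnor spheres]{Rational Pontryagin classes and circle actions on Milnor spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

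\begin{abstract}
Weiss discovered that a fiber bundle with fiber $\RR^d$ can have nonzero rational Pontryagin classes in degrees where no vector bundle of rank $d$ has any. We give a short proof by explicit examples. The circle acts on Milnor's $7$-spheres, and so on their open cones, which are homeomorphic to $\RR^8$. The signature theorem determines the Pontryagin classes of the associated bundles on $\CC P^\infty$, and each $p_m$ is nonzero for one of these bundles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
All cohomology in this paper has rational coefficients. An oriented vector bundle of rank $2n$ with Euler class $e$ satisfies
\begin{equation}\label{eqn-linear}
p_n=e^2,\qquad p_m=0\quad\text{for } m>n.
\end{equation}
Both sides of these equations make sense for more general bundles. Write $\TOP(d)$ for the homeomorphism group of $\RR^d$, write $\STOP(d)$ for its orientation preserving subgroup, and let $B\TOP$ be the colimit of the spaces $B\TOP(d)$. By work of Novikov, Sullivan and Kirby--Siebenmann \cite{Novikov,KS}, the map $B\Or\to B\TOP$ gives an identification
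\[ H^*(B\TOP)=\QQ[p_1,p_2,\dots]. \]
Every fiber bundle with fiber $\RR^d$ therefore has Pontryagin classes, and they are unchanged when a trivial line bundle is added.

Weiss \cite[Thm.~1.1.1]{Weiss} proved that \eqref{eqn-linear} fails for such bundles. His theorem provides constants $c_1,c_2>0$ such that $p_{n+k}\neq 0$ in $H^{4n+4k}(B\TOP(2n))$ whenever $n\ge c_1$ and $0<k<5n/4-c_2$. We give an elementary proof, in which $c_1=4$ and no upper bound on $k$ is needed.

\begin{thm}\label{thm-pmain}
For every $m\ge1$ there is a continuous action of the circle on $\RR^8$ whose associated bundle on $\CC P^\infty$ has $p_m\ne0$. Hence $p_m\neq0$ in $H^{4m}(B\TOP(d))$ for all $m\ge1$ and all $d\ge8$.
\end{thm}

\begin{cor}
If $n\ge5$, then $p_n\ne e^2$ in $H^{4n}(B\STOP(2n))$.
\end{cor}

\begin{proof}
Take the bundle of theorem~\ref{thm-pmain} for $m=n$, which is orientable, and add a trivial bundle of rank $2n-8>0$. The sum has $e=0$ and $p_n\neq0$.
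\end{proof}

Weiss obtains his theorem from a stronger statement about bundles of closed manifolds \cite[Thm.~1.1.4]{Weiss}. The same examples prove that statement too, again in a larger range.

\begin{thm}\label{thm-gmain}
Let $n\ge4$ and $k\ge1$. There is a closed smooth stably parallelized $(2n+4k)$-manifold $M$, and a bundle $E\to M$ with fiber a closed oriented topological $2n$-manifold, such that
\begin{itemize}
\item $\sign(E)\neq0$;
\item every monomial of degree $4n+4k$ in the Pontryagin classes of $E$, other than $p_{n+k}$, vanishes on $[E]$.
\end{itemize}
\end{thm}

Neither $M$ nor the fiber is asserted to be connected.

\begin{rem}\label{rem-earlier}
The proof in \cite{Weiss} rests on manifold calculus, the little disk operads and parametrized surgery. Krannich and Kupers \cite{KK} extended that approach and showed that, for $d\ge6$, every $p_m$ is nonzero on some $\RR^d$-bundle over $S^{4m}$.

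The simplest earlier proof known to us is due to Galatius and Randal-Williams \cite{GRW}, who show that the $p_m$ are algebraically independent in $H^*(B\TOP(d))$ for $d\ge6$. They use surgery to construct actions of cyclic groups of prime order on spheres. They compute the Hirzebruch classes of the cones modulo that prime, by means of integral refinements of these classes and of the family signature theorem. To return to rational cohomology they invoke Kupers' theorem \cite{Kupers} that $B\TOP(2n)$ has finite type for $2n\geq 6$, whose proof again uses manifold calculus and parametrized surgery. Without it their conclusion holds in $H^*(-;\ZZ)\otimes\QQ$, which does not by itself give theorem~\ref{thm-pmain}; see \cite[\S1.2]{GRW}.

Our actions are obtained by gluing two linear ones, and the circle has rational cohomology of its own. So we need no surgery, no integral refinements, no family signature theorem and no finiteness theorem. The proof of theorem~\ref{thm-pmain} uses only the classical facts listed in section~\ref{subsec-facts}.
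\end{rem}

\subsection{Overview}
Section~\ref{sec-actions} constructs circle actions on closed topological $8$-manifolds, depending on two even integers. Each action has three distinguished fixed points. It is linear near two of them, and near the third it is the cone on an action on a Milnor sphere. The signature theorem shows that the total Hirzebruch class at the third point is an affine combination of those at the other two, up to one term of degree $8$. The conditions $p_m=0$ are not linear in the Hirzebruch classes, so there is no reason for such a combination to satisfy them. Section~\ref{sec-coef} confirms this by computing one coefficient of a polynomial, which proves theorem~\ref{thm-pmain}. Section~\ref{sec-numbers} proves theorem~\ref{thm-gmain}, with the help of a theorem of Ebert on smooth bundles.

\subsection{Credits and limitations}
The plan of coning off an action on a sphere, and then solving for the Hirzebruch classes at the cone point by localization and a signature theorem, is taken from \cite{GRW}. Its non-equivariant ancestor is Milnor's computation of $p_2$ in \cite{Milnor}. The $8$-manifolds that we use are Milnor's, and were studied by Eells and Kuiper \cite{EK}. Group actions on Milnor spheres are also well known; see for instance \cite{Davis,GZ}. Proposition~\ref{prop-three} is an instance of the localization formula \cite{AB}, and the vanishing in lemma~\ref{lem-sign} is an instance of the multiplicativity theorem of \cite{CHS}. We prove both directly. The contribution of this paper is the choice of actions together with the computation in section~\ref{sec-coef}.

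The nonvanishing in theorem~\ref{thm-pmain} is not new, as remark~\ref{rem-earlier} explains. We do not recover the cases $d=6,7$ or the algebraic independence in \cite{GRW}. Nor do we recover the supplements \cite[Props.~1.1.5 and 6.1.1]{Weiss} to Weiss's main theorems, which lead to bundles over spheres.

\section{Circle actions with a conical fixed point}\label{sec-actions}

\subsection{Three classical facts}\label{subsec-facts}
For a polynomial $P$ in the $p_i$ and a monomial $\mu$, let $\coef(P,\mu)$ be the coefficient of $\mu$ in $P$.

\begin{itemize}
\item[(A)] The Hirzebruch polynomial $\sL_m\in H^{4m}(B\TOP)$ has
\[
\beta_m:=\coef(\sL_m,p_1^m)=\frac{2^{2m}B_{2m}}{(2m)!},\qquad
h_m:=\coef(\sL_m,p_m)=(2^{2m-1}-1)\,|\beta_m|,
\]
where $B_{2m}$ is the Bernoulli number \cite[\S1.5]{Hirz}. We only use that $\beta_m\neq0$ and $h_m\ne0$. In particular $\QQ[p_1,p_2,\dots]=\QQ[\sL_1,\sL_2,\dots]$.
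\item[(B)] Microbundles are stably classified by $B\TOP$ \cite{Micro,Kister}, so they have Pontryagin classes. A closed oriented topological $4m$-manifold $X$, with tangent microbundle $TX$, satisfies $\sign(X)=\langle\sL_m(TX),[X]\rangle$; see \cite{Novikov,KS}.
\item[(C)] If an oriented vector bundle of rank $4$ on $S^4$ has Euler number $1$, then the total space of its sphere bundle is homeomorphic to $S^7$ \cite[\S\S2--3]{Milnor}. (Milnor writes down a Morse function with two critical points.)
\end{itemize}

Let $\TT$ be the circle group. Then $H^*(B\TT)=\QQ[t]$, where $t$ is the Euler class of the standard representation. For a $\TT$-space $X$ put $X_\TT=E\TT\times_\TT X$ and $H^*_\TT(X)=H^*(X_\TT)$. In any given degree, $B\TT$ may be replaced by $\CC P^N$ with $N$ large. If $X$ is homeomorphic to a Euclidean space and $P\in H^*(B\TOP)$, we write $P(X)\in\QQ[t]$ for the value of $P$ on the bundle $X_\TT\to B\TT$. The representation $\CC(a,b)$ of $\TT$ on $\CC^2$ with weights $a$ and $b$ has Euler class $ab\,t^2$ and total Pontryagin class $(1+a^2t^2)(1+b^2t^2)$.

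\subsection{Some manifolds and their symmetries}
Fix even integers $a$ and $b$, and put
\[
x=ab-1,\qquad \eta=\CC(1,1),\qquad \xi_+=\CC(a,b),\qquad \xi_-=\CC(x,1).
\]
Let $S^4$ be the unit sphere of $\eta\oplus\RR$. It is the union of two hemispheres $D_+$ and $D_-$, each a copy of the unit disk of $\eta$. Their centers $q_+$ and $q_-$ are fixed by $\TT$. Orient $S^4$ by the orientation of $\eta$ on $D_+$.

\begin{lem}\label{lem-glue}
There is an oriented $\TT$-vector bundle $\xi$ on $S^4$, with invariant metric, which restricts to $D_\pm\times\xi_\pm$ over $D_\pm$. Its Euler number is $1$.
\end{lem}

\begin{proof}
The circle acts freely on the equator $S^3$, with quotient $S^2$. The equivariant bundles $S^3\times\xi_+$ and $S^3\times\xi_-$ descend to oriented bundles of rank $4$ on $S^2$. Their second Stiefel--Whitney numbers are $a+b$ and $x+1$ modulo $2$, and both of these are even. Since $w_2$ detects $\pi_1\SOr(4)=\ZZ/2$, both bundles on $S^2$ are trivial. An orientation preserving isometry between them lifts to an equivariant isometry $S^3\times\xi_+\to S^3\times\xi_-$. We use it to glue.

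Let $v\in H^4_\TT(S^4)$ be the image of the Thom class in $H^4_\TT(S^4,D_-)$. Then $t^2,v$ is a basis of $H^4_\TT(S^4)$. The class $v$ restricts to $t^2$ at $q_+$ and to $0$ at $q_-$. The equivariant Euler class of $\xi$ restricts to $(x+1)t^2$ at $q_+$ and to $xt^2$ at $q_-$, so it equals $xt^2+v$. Forgetting the action, we find that the Euler number is $1$.
\end{proof}

Let $F$ be the Thom space of $\xi$, with its $\TT$-action and its point at infinity $q_\infty$. The invariant neighborhood
\[ V=F\smallsetminus S^4 \]
of $q_\infty$ is the open cone on the sphere bundle of $\xi$. By (C) it is homeomorphic to $\RR^8$. \emph{These $\TT$-spaces $V$ are the examples for theorem~\ref{thm-pmain}.}

It follows that $F$ is a closed topological $8$-manifold. Let $\tau$ be the vertical tangent microbundle of $F_\TT\to B\TT$. The fixed points $q_+$, $q_-$, $q_\infty$ give three sections. Along them, $\tau$ restricts to the bundles associated with $\eta\oplus\xi_+$, $\eta\oplus\xi_-$ and $V$, because these are models for invariant neighborhoods of the three points.

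Let $U\in H^4_\TT(F)$ be the equivariant Thom class of $\xi$. Its restrictions to the three points are
\begin{equation}\label{eqn-U}
U|_{q_+}=(x+1)t^2,\qquad U|_{q_-}=xt^2,\qquad U|_{q_\infty}=0.
\end{equation}
Since the Euler number is $1$, the Thom isomorphism shows that $1,U,U^2$ restrict to a basis of $H^*(F)$. We can orient $F$ so that $\langle U^2,[F]\rangle=1$, and then $\sign(F)=1$. By the Leray--Hirsch theorem, $1,U,U^2$ is a basis of $H^*_\TT(F)$ over $\QQ[t]$.

\subsection{Characteristic classes at the cone point}
Let $P\in H^{4m}(B\TOP)$, where $m\ge1$. There are unique rational numbers $\alpha_0$, $\alpha_1$ and $\kappa(P)$ such that
\begin{equation}\label{eqn-expand}
P(\tau)=\alpha_0\,t^{2m}+\alpha_1\,t^{2m-2}U+\kappa(P)\,t^{2m-4}U^2,
\end{equation}
with the convention that $\kappa(P)=0$ if $m=1$.

\begin{prop}\label{prop-three}
We have
\[ P(V)=(x+1)\,P(\eta\oplus\xi_-)-x\,P(\eta\oplus\xi_+)+x(x+1)\,\kappa(P)\,t^{2m}. \]
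\end{prop}

\begin{proof}
Let $f(u)=\alpha_0+\alpha_1u+\kappa(P)u^2$. Restrict \eqref{eqn-expand} to the three fixed points. By \eqref{eqn-U}, the classes $P(V)$, $P(\eta\oplus\xi_-)$ and $P(\eta\oplus\xi_+)$ are $t^{2m}$ times $f(0)$, $f(x)$ and $f(x+1)$, respectively. Finally
\[ (x+1)f(x)-xf(x+1)=f(0)-x(x+1)\kappa(P). \qedhere \]
\end{proof}

We can interpret $\kappa(P)$ as a Pontryagin number. For $m\ge2$ let $M_m=(S^2)^{2m-4}$, and let $t_i\in H^2(M_m)$ be the orientation class of the $i$-th factor. Let $Q\to M_m$ be the smooth principal $\TT$-bundle with Euler class $\sum_i t_i$. Then
\[ \pi\colon E_m=Q\times_\TT F\longrightarrow M_m \]
is a bundle with fiber $F$, and $E_m$ is a closed oriented topological $4m$-manifold.

\begin{lem}\label{lem-number}
For $m\ge2$ we have $\langle P(TE_m),[E_m]\rangle=(2m-4)!\,\kappa(P)$.
\end{lem}

\begin{proof}
Choose a Riemannian metric on $M_m$ and a connection on $Q$. For nearby points $z,z'\in E_m$, record the initial vector of the short geodesic from $\pi(z)$ to $\pi(z')$, together with the parallel transport of $z'$ back along it to the fiber through $z$. This identifies $TE_m$ with the Whitney sum of $\pi^*TM_m$ and the pullback of $\tau$. As $TM_m$ is stably trivial, $P(TE_m)$ is the pullback of \eqref{eqn-expand}. On $M_m$ the class $t^{2m-4}$ becomes $(2m-4)!\,t_1\cdots t_{2m-4}$, and higher powers of $t$ become zero.
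\end{proof}

\begin{lem}\label{lem-sign}
We have $\kappa(\sL_2)=1$, and $\kappa(\sL_m)=0$ for $m\ne2$.
\end{lem}

\begin{proof}
The case $m=1$ is our convention. For $m\ge2$, fact (B) and lemma~\ref{lem-number} give $\sign(E_m)=(2m-4)!\,\kappa(\sL_m)$. If $m=2$, then $E_m=F$ has signature $1$.

Let $m>2$. By Leray--Hirsch, $H^*(E_m)$ is free over $H^*(M_m)$, hence free over $\QQ[t_1]/(t_1^2)$. So the kernel and the image of multiplication by $t_1$ coincide. By Poincar\'e duality, that kernel is the orthogonal complement of that image. Thus $t_1H^{2m-2}(E_m)$ is its own orthogonal complement in $H^{2m}(E_m)$, and $\sign(E_m)=0$.
\end{proof}

Write $\sL=1+\sL_1+\sL_2+\cdots$. Proposition~\ref{prop-three} and lemma~\ref{lem-sign} combine to give all characteristic classes of $V$:
\begin{equation}\label{eqn-key}
\sL(V)=(x+1)\,\sL(\eta\oplus\xi_-)-x\,\sL(\eta\oplus\xi_+)+x(x+1)\,t^4.
\end{equation}

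\section{A nonzero coefficient}\label{sec-coef}

\subsection{Dependence on the weights}
We now let the even integers $a$ and $b$ vary. The convenient parameters are
\[ x=ab-1,\qquad y=a^2+b^2. \]

\begin{lem}\label{lem-dense}
If $f\in\QQ[x,y]$ satisfies $f(ab-1,a^2+b^2)=0$ for all even integers $a,b$, then $f=0$.
\end{lem}

\begin{proof}
The polynomial $f(ab-1,a^2+b^2)$ in $a,b$ vanishes on $2\ZZ\times2\ZZ$, hence on $\RR^2$. The map $(a,b)\mapsto(ab-1,a^2+b^2)$ has Jacobian $2b^2-2a^2$, so its image contains a nonempty open subset of $\RR^2$.
\end{proof}

The total Pontryagin classes at the two linear fixed points are
\begin{align*}
p(\eta\oplus\xi_-)&=(1+t^2)^3\,(1+x^2t^2),\\
p(\eta\oplus\xi_+)&=(1+t^2)^2\,\bigl(1+yt^2+(x+1)^2t^4\bigr).
\end{align*}
So for $P\in H^{4m}(B\TOP)$, $m\ge1$, we have $P(\eta\oplus\xi_\pm)=P^\pm(x,y)\,t^{2m}$ with polynomials $P^\pm\in\QQ[x,y]$. The polynomial $P^-$ does not involve $y$. Each $p_i^+$ has degree at most $1$ in $y$, and $p_1^+=y+2$. Among the monomials in the $p_i$ of degree $4m$, only $p_1^m$ has $m$ factors. Therefore
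\begin{equation}\label{eqn-plus}
P^+=\coef(P,p_1^m)\,y^m+(\text{terms of lower degree in }y).
\end{equation}

\begin{prop}\label{prop-coef}
For $P\in H^{4m}(B\TOP)$, $m\ge1$, there is a polynomial $P^\infty\in\QQ[x,y]$ such that $P(V)=P^\infty(x,y)\,t^{2m}$ for all even $a,b$. The coefficient of $xy^m$ in $P^\infty$ is
\[ -\frac{\beta_m}{h_m}\,\coef(P,p_m). \]
\end{prop}

\begin{proof}
By \eqref{eqn-key} and \eqref{eqn-plus}, for every $j\ge1$ we have $\sL_j(V)=\lambda_j(x,y)\,t^{2j}$, where $\lambda_j\in\QQ[x,y]$ has the form
\[ \lambda_j=-\beta_j\,x\,y^j+(\text{terms of lower degree in }y). \]
Using (A), write $P=R(\sL_1,\dots,\sL_m)$, where $R$ is homogeneous of weight $m$ when its $j$-th variable has weight $j$. Put $P^\infty=R(\lambda_1,\dots,\lambda_m)$. The coefficient of $y^m$ in $P^\infty$ is then
\[ R(-\beta_1x,\dots,-\beta_mx)\in\QQ[x]. \]
A monomial of $R$ with two or more factors contributes a multiple of $x^2$. The only other monomial is $\sL_m$. Its coefficient in $R$ is $\coef(P,p_m)/h_m$, as one sees by comparing coefficients of $p_m$.
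\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of theorem~\ref{thm-pmain}]
Apply proposition~\ref{prop-coef} to $P=p_m$. The coefficient of $xy^m$ in $p_m^\infty$ is $-\beta_m/h_m$, which is nonzero by (A). By lemma~\ref{lem-dense} there are even integers $a,b$ such that $p_m^\infty(ab-1,a^2+b^2)\neq0$. For the corresponding action of $\TT$ on $V\cong\RR^8$, the class $p_m(V)$ is a nonzero multiple of $t^{2m}$. Adding a trivial bundle of rank $d-8$ does not change this class. So $p_m\neq0$ in $H^{4m}(B\TOP(d))$ for every $d\ge8$.
\end{proof}

\section{Pontryagin numbers of manifold bundles}\label{sec-numbers}

\subsection{Removing the decomposable numbers}
The manifolds $E_m$ have signature zero for $m>2$. To prove theorem~\ref{thm-gmain} we combine them with smooth bundles, which come from the following result.

\begin{itemize}
\item[(D)] (Ebert \cite[Thm.~A]{Ebert}.) Let $c\in H^i(B\SOr(2n))$ be nonzero, where $i>2n$. Then there is a smooth oriented bundle with closed connected $2n$-dimensional fibers such that the fiber integral of $c$, evaluated on the vertical tangent bundle, is nonzero.
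\end{itemize}

Fix $n\ge4$ and $k\ge1$, and put $m=n+k$. Call a bundle $E\to M$ \emph{admissible} if $M$ is a closed smooth stably parallelized manifold of dimension $4m-2n$, and the bundle is oriented with closed topological $2n$-manifolds as fibers. For now the fiber may depend on the component of $M$. An admissible bundle defines a linear form
\[ \nu_E\colon H^{4m}(B\TOP)\to\QQ,\qquad \nu_E(P)=\langle P(TE),[E]\rangle. \]
These forms make up an additive group, since we can take disjoint unions and reverse the orientation of $M$.

\begin{lem}\label{lem-annih}
If $\nu_E(P)=0$ for all admissible bundles, then $\coef(P,p_m)=0$.
\end{lem}

\begin{proof}
Suppose first that $\coef(P,p_1^m)\ne0$. Then $P$ is nonzero on $B\SOr(2)$, hence on $B\SOr(2n)$. By (D) there is a smooth bundle for which the fiber integral of $P$ is a nonzero class of degree $4m-2n$. Rational homology agrees with rational framed bordism, so this class is nonzero on some closed stably parallelized manifold $M$ mapping to the base. The pullback $E\to M$ is admissible, and $TE$ is stably isomorphic to its vertical tangent bundle. So $\nu_E(P)\neq0$, a contradiction. We conclude that $\coef(P,p_1^m)=0$.

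Next, for any even $a,b$, consider the composition
\[ E_m\longrightarrow (S^2)^{2m-4}\longrightarrow (S^2)^{2m-n}, \]
where the second map forgets $n-4$ factors. Over a disk in $(S^2)^{2m-n}$, the principal bundle $Q$ is pulled back from the forgotten factors. So the composition is a fiber bundle, and its fiber is the total space of an $F$-bundle on $(S^2)^{n-4}$, of dimension $2n$. It is therefore admissible, and lemma~\ref{lem-number} gives $\kappa(P)=0$ for all even $a,b$. By proposition~\ref{prop-three} and lemma~\ref{lem-dense},
\[ P^\infty=(x+1)P^--xP^+\quad\text{in }\QQ[x,y]. \]
Compare the coefficients of $xy^m$, using proposition~\ref{prop-coef} and \eqref{eqn-plus}. The result is
\[ \frac{\beta_m}{h_m}\,\coef(P,p_m)=\coef(P,p_1^m)=0. \qedhere \]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-gmain}]
The vector space $H^{4m}(B\TOP)$ has finite dimension. So lemma~\ref{lem-annih} says that the linear form $\coef(-,p_m)$ is a rational linear combination of the forms $\nu_E$. Clearing denominators, we obtain an admissible bundle $E\to M$ and an integer $r\neq0$ with $\nu_E=r\coef(-,p_m)$. Every monomial other than $p_m$ vanishes on $[E]$, and $\sign(E)=\nu_E(\sL_m)=rh_m\ne0$.

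It remains to make the fibers over the components $M_1,\dots,M_s$ of $M$ the same. Call these fibers $N_1,\dots,N_s$, and add to $E$ the trivial bundles $M_i\times N_j\to M_i$ for all $i\ne j$. Their Pontryagin numbers vanish, since $M_i$ is stably parallelized of positive dimension. So $\nu_E$ is unchanged, and every fiber is now $N_1\sqcup\dots\sqcup N_s$.
\end{proof}

\subsection{Further remarks}

\begin{expl}
Formula \eqref{eqn-key} can be tested against a smooth action. For $a=b=2$ the weights at $q_\pm$ are those of a linear action on $\mathbb HP^2$, whose third fixed point has weights $2,2,3,1$. In units of $t^2$ and $t^4$, the pairs $(p_1,\,45\sL_2)$ are $(12,66)$ for $\eta\oplus\xi_-$ and $(10,131)$ for $\eta\oplus\xi_+$. With $x=3$, formula \eqref{eqn-key} gives
\[ (4\cdot12-3\cdot10,\;\;4\cdot66-3\cdot131+12\cdot45)=(18,411). \]
This is the pair belonging to $\CC(2,2)\oplus\CC(3,1)$, as it should be.
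\end{expl}

\begin{rem}
Proposition~\ref{prop-coef} and lemma~\ref{lem-dense} apply to every $P$ of degree $4m$ with $\coef(P,p_m)\ne0$. So they also show that, in $H^*(B\TOP(8))$, no $p_m$ is a polynomial in $p_1,\dots,p_{m-1}$.
\end{rem}

\end{document}
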